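\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\proj{\mathbb{P}}
\def\Oh{{\cal O}}
\def\Dn{\mathcal{D}}
\def\Hd{\mathcal{H}_{(\mathbf d)}}
\def\PD{\mathcal{P}_D}
\def\mun{\mu_{\rm norm}}
\def\mum{\mu_{\max}}
\def\dpr{d_{\proj}}
\def\dist{{\rm dist}}
\def\vol{{\rm vol}}
\def\e{\varepsilon}
\def\z{\zeta}
\def\algo{\begin{center}\begin{minipage}{4.7in}\begin{tabbing}
nn\= nn\= nn\= nn\= \kill}
\def\falgo{\end{tabbing}\end{minipage}\end{center}}
\title{\bf All Zeros of a Polynomial System in Almost Linear Time
under Finite Precision}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
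\maketitle

\begin{quote}
{\small {\bf Abstract.}
A nonsingular system of $n$ complex forms of degree $D$ in $n+1$
variables has $D^n$ zeros. We show that, for any $\delta>0$, a Las Vegas
algorithm approximates all of them with $D^{(1+\delta)n}$ bit operations,
times a power of the \emph{logarithm} of the condition number. The bound
holds for every such system, for all $n$ and $D$, and its exponent is
optimal up to $\delta$. In the same time, with the number of requested
bits in place of that logarithm, we solve arbitrary square systems in a
backward stable way and test overdetermined systems for approximate
solvability.}
\end{quote}

\section{Introduction}

A system of $n$ complex homogeneous equations of degrees
$d_1,\ldots,d_n\le D$ in $n+1$ unknowns has, as a rule,
$\Dn=d_1\cdots d_n$ projective zeros. The cost of approximating them is
the subject of the series of papers that Shub and Smale began
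with~\cite{Bez1}. As $\Dn$ can be exponential in the number $N$ of
coefficients, Smale's 17th problem~\cite{Smale} asks for one zero only,
and only on the average. It was settled through the work of Beltr\'an and
Pardo~\cite{BP}, B\"urgisser and Cucker~\cite{BC}, and
Lairez~\cite{La17,La20}. Briquel, Cucker, Pe\~na and
Roshchina~\cite{BCPR} took up the issue of finite precision. They showed
that one zero can be found with numbers having, on the average,
$\Oh(D^3N(n+1)^{D+1})$ bits.

Behind these results stands a larger question. How much does it cost,
with finite precision, to solve a given system \emph{completely}? One
needs time $\Dn$ to write the answer down. For $n=1$ this bound is
essentially attained on well-conditioned inputs~\cite{Moroz,IM}. For
$n\ge2$ the two main families of algorithms miss it, for different
reasons.

Exact methods~\cite{Re89,GLS,HL} go through a univariate polynomial of
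degree $\Dn$. For rational data its coefficients typically have about
$\Dn$ bits. Hence even the algorithm of van der Hoeven and
Lecerf~\cite{HL}, which is nearly linear in the size of this object, has
a bit-cost of about $\Dn^2$. Homotopy methods work with short numbers,
but they evaluate the system at least once for each zero. Done directly,
this costs $N\Dn$, which is again $\Dn^2$ for fixed $n$ and equal
degrees. The average bound that follows from~\cite{BP} is $N^2\Dn$ up to
factors polynomial in $n$ and $D$, so it is close to $\Dn$ only when $N$
is much smaller than $\Dn$. Moreover, on an individual system the step
counts in~\cite{Bez1,BC} are polynomial in the condition number, and thus
exponential in the number of digits that are lost.

The goal of this paper is to show that the obvious lower bound is
essentially the truth. Below, $\Hd$ is the space of systems with degrees
$d_1,\ldots,d_n$, with the Bombieri-Weyl norm, $D=\max d_i$, and
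$\mun(f,\z)$ is the condition number of a zero $\z$. As in~\cite{BCPR},
the input is a routine that delivers the coefficients of $f$ to any
requested precision. Section~\ref{sec:prelim} has the details. Our first
main result is the following.
\medskip

\noindent{\bf Theorem~A.}\quad{\em
For every $\delta>0$ there are a constant $c$ and a Las Vegas algorithm
with the following properties. Given any $f\in\Hd$ with
$\frac12\le\|f\|\le2$ and any integer $b\ge1$, it returns a list of
approximate zeros of $f$. They are associated with pairwise distinct
simple zeros and lie within $2^{-b}$ of them. Every zero $\z$ with
$\mun(f,\z)\le 2^b$ is among the associated zeros. The expected bit-cost
is at most
$$
   c\,D^{(1+\delta)n}\,b^{\,c}.
$$
For fixed $n$ the same can be done with expected bit-cost
$D^n(b+\log D)^{\Oh(1)}$.
}
\medskip

The expectation is over the coin tosses of the algorithm only. Nothing is
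assumed about the remaining zeros of $f$, which may be multiple or fill
components of positive dimension.

Our second result draws the consequences for complete solving. We write
$\mum(f)$ for the largest condition number of a zero of $f$.
\medskip

\noindent{\bf Theorem~B.}\quad{\em
For every $\delta>0$ there are a constant $c$ and Las Vegas algorithms
that do the following on input $f\in\Hd$ with $\|f\|=1$.
\begin{enumerate}
\item[(i)] If all zeros of $f$ are simple, return approximate zeros for
all $\Dn$ of them, with expected bit-cost at most
$c\,D^{(1+\delta)n}(1+\log\mum(f))^c$. The average of this cost over the
unit sphere of $\Hd$ is at most $c\,D^{(1+\delta)n}$.
\item[(ii)] For arbitrary $f$ and a given $b\ge1$, read $b+\Oh(\log N)$
bits of each coefficient, and return a system $\tilde f$ with
$\|\tilde f-f\|\le2^{-b}$ together with approximate zeros for $\Dn$
distinct zeros of $\tilde f$. The expected bit-cost is at most
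$c\,D^{(1+\delta)n}b^{\,c}$.
\end{enumerate}
}

The study of round-off for polynomial systems began with a feasibility
problem, over the reals~\cite{CS}. Our third result deals with
feasibility over $\C$. For a system $f$ of $m>n$ forms of degree $D$ in
$n+1$ variables let $\nu(f):=\min_{\|x\|=1}\|f(x)\|$. This is the
distance from $f$ to the set of systems that have a zero.
\medskip

\noindent{\bf Theorem~C.}\quad{\em
For every $\delta>0$ there are a constant $c$ and a randomized algorithm
which, given such an $f$ with $\|f\|=1$ and $b\ge1$, returns with
probability at least $\frac12$ a point $x\ne0$ with
$$
   \frac{\|f(x)\|}{\|x\|^D}\le 2^{-b}+(mD)^{cn}\,\nu(f).
$$
Its expected bit-cost is at most $c\,D^{(1+\delta)n}(mb)^c$.
}
\medskip

In particular, solvable systems can be told apart, within this time, from
those with $\nu(f)\ge2^{1-b}$, however singular their solutions are. Three
remarks should precede the proofs.

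{\bf (1)} If the degrees are equal then $D^n=\Dn$, and if $n$ is fixed
then $D^n$ is of the order of $N$. In both cases the exponent in
Theorems~A and~B is optimal up to $\delta$. For instance, the $D^2$
intersection points of two plane curves of degree $D$ cost $D^2$ times a
power of $\log(D\mum)$. For growing $n$ and very unbalanced degrees,
$D^n$ can be much larger than $N+\Dn$, and we claim no optimality there.

{\bf (2)} The proof has three parts. First, we follow the paths of the
total degree homotopy by extrapolation of high order. A step is then as
long as the distance to the nearest singularity \emph{on the same sheet}
of the solution curve, and there are only $\Oh(n^2)$ singularities per
sheet. Steps of this kind are classical for algebraic
functions~\cite{CC} and are used in practice~\cite{TVV}. Averaging
critical values over the sheets was done in one variable by Kim, Martens
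and Sutherland~\cite{KMS}. Second, for large $n$, all paths share one
evaluation table of the type invented by Kedlaya and Umans~\cite{KU},
whose technique is also used in~\cite{HL} and, numerically,
in~\cite{GHHKS}. Third, for small $n$, we replace $f$ by $\Oh(D^n)$ local
models of logarithmic degree. This carries an idea of
Moroz~\cite{Moroz,IM} over to projective space.

{\bf (3)} We have made no effort to keep $c$ small, and we do not propose
these algorithms for implementation. We do not know whether the
dependence on $b$ can be made almost linear as well, nor whether
randomization can be avoided at the same cost.

\section{Preliminaries}\label{sec:prelim}

\subsection{Setting and Notation}

We assume $d_i\ge2$ throughout. A form of degree $d$ is written as
$\sum_{|\alpha|=d}\binom d\alpha^{1/2}a_\alpha X^\alpha$, and $\|f\|$ is
the Euclidean norm of the vector of all the $a_\alpha$ of $f\in\Hd$. Then
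$|f_i(x)|\le\|f_i\|\|x\|^{d_i}$. Since $(D+k)/k\le D$ for $k\ge2$, we have
$N\le n\binom{n+D}n\le2nD^n$. Vectors carry the Euclidean norm, linear
and bilinear maps the operator norm, and $B(x,r)$ is a closed ball. The
angular distance in $\proj^n$ is $\dpr$, and $\log$ is in base~2.

The systems having a zero which is not simple form the discriminant
hypersurface $\Sigma\subset\Hd$. Its degree is (see~\cite{BJ})
\begin{equation}\label{eq:degree}
  n\Dn+\Big(\sum_i d_i-n-1\Big)\sum_i\frac{\Dn}{d_i}\;=\;D^{\Oh(n)}.
\end{equation}

We also use the space $\PD$ of polynomial maps $\C^n\to\C^n$ of degree at
most $D$. Its dimension is $N_0\le2nD^n$, and $|F|$ denotes the Euclidean
norm of the monomial coefficients of $F\in\PD$.

\subsection{Approximate Zeros, Condition and Cost}

A point $x$ is an \emph{approximate zero} of $f$ associated with the zero
$\z$ if its iterates $x_k$ under the projective Newton map satisfy
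$\dpr(x_k,\z)\le2^{1-2^k}\dpr(x,\z)$. With $T_x:=x^\perp$, the condition
number is
$$
 \mun(f,x):=\|f\|\,\big\|(Df(x)_{|T_x})^{-1}
 {\rm diag}\big(\sqrt{d_i}\,\|x\|^{d_i-1}\big)\big\|.
$$
The first two statements below are due to Shub and Smale~\cite{Bez1} (for
the constant see~\cite{La17}) and the third is from~\cite{BP}.

\begin{theorem}\label{thm:known}
Let $f(\z)=0$.
\begin{enumerate}
\item[(i)] If $\dpr(x,\z)\le1/(3D^{3/2}\mun(f,\z))$ then $x$ is an
approximate zero associated with $\z$. In particular, no other simple
zero is this close to $\z$.
\item[(ii)] $\mun(f,\z)\le\|f\|/\dist(f,\Sigma)$.
\item[(iii)] The average of $\sum_{\z:f(\z)=0}\mun^2(f,\z)$ over the unit
sphere of $\Hd$ is at most $nN\Dn$.\qed
\end{enumerate}
\end{theorem}

\emph{Bit-cost} is running time on a random access machine with
logarithmic cost and fair coins. Obtaining all the $a_\alpha$ with error
$2^{-p}$ is charged $Np^{\Oh(1)}$. The \emph{bit-size} of a Gaussian
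rational is the largest length of the numerators and denominators of its
real and imaginary parts. It is \emph{dyadic} if these denominators are
powers of two. Constants in $\Oh(\ )$ are universal, except where $n$ is
declared to be fixed.

\subsection{Three Tools}

The first is a quantitative inverse function theorem.

\begin{lemma}\label{lem:newton}
Let $R\ge1$ and $r:=1/(2R^2)$. Let $\Phi$ be a holomorphic map to $\C^n$,
defined near $B(x,r)\subset\C^n$, with $\|D^2\Phi\|\le R$ on this ball
and $\|D\Phi(x)^{-1}\|\le R$.
\begin{enumerate}
\item[(i)] For $z,z'\in B(x,r)$ we have
$\|D\Phi(z)^{-1}\|\le2\|D\Phi(x)^{-1}\|$ and
$\|z-z'\|\le2R\|\Phi(z)-\Phi(z')\|$.
\item[(ii)] If $\|\Phi(x)\|\le1/(16R^3)$ then $\Phi$ has a unique zero
$\z$ in $B(x,r)$, and $\|\z-x\|\le2R\|\Phi(x)\|$. Starting at $x$, $k$
iterations of $T(z):=z-D\Phi(x)^{-1}\Phi(z)$, each performed with error
at most $\e\le r/8$, give $\z$ with error at most $2^{-k}+2\e$.
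\end{enumerate}
\end{lemma}

\begin{proof}
On the ball, $\|DT\|\le R^2r=\frac12$. This gives (i). In (ii), $T$
contracts $B(x,2R\|\Phi(x)\|)\subseteq B(x,r/4)$ into itself. The
perturbed iterates stay in $B(\z,r/4)$, and their errors add up to at
most $2\e$.
\end{proof}

The second removes duplicates from a long list.

\begin{lemma}\label{lem:sort}
Given $k$ points of $\R^m$ and $\e>0$, with $m$ rounds of sorting one can
split the points into groups of diameter at most $k\sqrt m\,\e$, in such
a way that points at distance at most $\e$ are in the same group.
\end{lemma}

\begin{proof}
For each coordinate in turn, sort every current group by this coordinate
and cut it at all gaps larger than $\e$.
\end{proof}

The third is a tube estimate in the tradition of~\cite{Re87,Demmel}. Let
$v_k:=\pi^k/k!$ and let $Y$ be a complex affine variety of pure dimension
$k$. We recall from~\cite{Chirka} that, for $y\in Y$ and any point $a$,
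\begin{equation}\label{eq:lelong}
 \vol_{2k}(Y\cap B(y,r))\ge v_kr^{2k},\qquad
 \vol_{2k}(Y\cap B(a,r))\le\deg(Y)\,v_kr^{2k}.
\end{equation}
Also, by Wirtinger's theorem, the volume of a piece of a complex
hypersurface is the sum of the volumes of its projections to the
coordinate hyperplanes, counted with multiplicity.

\begin{lemma}\label{lem:tube}
Let $Z\subset\C^k$ be a hypersurface of degree at most $\Delta$, and let
$q$ be uniform in a cube of side $L$ of $\R^{2k}$ parallel to the axes.
Then $\dist(q,Z)\le\theta$ with probability at most
$300\,\Delta k^4\theta^2/L^2$.
\end{lemma}

\begin{proof}
We may assume $4k(k+1)\theta\le L$, since otherwise the bound exceeds~1.
Let $U$ be the set of points of the cube within $\theta$ of $Z$, and put
$r:=k\theta$. For $q\in U$, the part of $Z$ in $B(q,r+\theta)$ has volume
at least $v_{k-1}r^{2k-2}$. It lies in the concentric cube of side
$L':=L+2(r+\theta)$, in which $Z$ has volume at most
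$k\Delta L'^{\,2k-2}$ by Wirtinger's theorem. Integrating over $q\in U$,
$$
 \vol(U)\,v_{k-1}r^{2k-2}\le v_k(r+\theta)^{2k}\,k\Delta L'^{\,2k-2}.
$$
Hence $\vol(U)\le\pi e^3\Delta(k+1)^2\theta^2L^{2k-2}$.
\end{proof}

\begin{corollary}\label{cor:perturb}
Given $b\ge1$, one can draw $h\in\Hd$ with $\|h\|\le2^{-b}$, whose
$a_\alpha$ are dyadic of bit-size $b+\Oh(n\log D)$, so that for every
$q\in\Hd$ we have $\dist(q+h,\Sigma)\ge2^{-b}D^{-\Oh(n)}$ with
probability at least $\frac34$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:tube} and~\eqref{eq:degree} to a cube whose side is
the largest power of two below $2^{-b}/\sqrt{2N}$. Then round down to a
dyadic grid so fine that no point moves by more than $\theta/2$. The
result is uniform on this grid.
\end{proof}

\subsection{Roadmap}

Section~\ref{sec:eval} shows how to avoid paying $N$ for each evaluation.
Section~\ref{sec:homotopy} is the core of the paper. It solves a system
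in $\PD$ with a number of evaluations per zero that is polynomial in $n$,
$D$ and the number of bits. For large $n$ a power of $D$ is harmless. For
small $n$ it is not, and we apply this result to local models instead.
The pieces are assembled in Section~\ref{sec:A}, and Theorems~B and~C are
deduced in Sections~\ref{sec:B} and~\ref{sec:C}.

\section{Cost Bounds for Evaluation}\label{sec:eval}

\subsection{Many variables}

The next result is a version of the data structure in~\cite{KU}. We prove
it because we need the primes to be governed by the total degree.

\begin{proposition}\label{prop:KU}
For every $\delta>0$ there is $n_0(\delta)$ such that the following holds
for $n\ge n_0(\delta)$ and $\lambda\ge nD$. Any $F\in\PD$ with dyadic
coefficients of bit-size at most $\lambda$ can be preprocessed with
bit-cost $D^{(1+\delta)n}\lambda^{\Oh(1)}$, so that its exact value at a
point of bit-size at most $\lambda$ is then obtained with bit-cost
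$D^{\delta n}\lambda^{\Oh(1)}$.
\end{proposition}

\begin{proof}
Each component of $F$ has $\binom{n+D}n$ monomials. If $D<n$, this number
is at most $\min\{4^n,(n+1)^D\}$. The first bound is at most
$D^{\delta n}$ when $D\ge4^{1/\delta}$, and the second is so for smaller
$D$ once $n$ is large. If $D\ge n$ the number is at most $4^D$, hence at
most $\lambda^2$ when $\lambda\ge2^D$. In all these cases we evaluate
term by term. So assume $D\ge n$ and $\lambda<2^D$.

Homogenize, clear denominators, and separate the real and imaginary parts
of the coefficients. The value of a form $P$ at $a+ia'$ is found by
interpolation from its values at $a+ka'$, $k=0,\ldots,D$. Thus it
suffices to evaluate an integer form $P$ of degree $D$ in $n+1$ variables
at integer points, all data having $\ell=\lambda^{\Oh(1)}$ bits.

The value is at most $2^{4D\ell}$ in modulus. By Chebyshev's estimate and
Chinese remaindering, it can be recovered from its residues modulo the
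primes $p=\Oh(D\ell)$. For each such $p$, reduce the coefficients and the
point to $\{0,\ldots,p-1\}$ and regard them as integers again. This is a
problem of the same kind with $\Oh(\log(D\ell))=\Oh(D)$ bits. A second
reduction uses primes $\Oh(D^2)$ and leaves $\Oh(\log D)$ bits. A third
uses primes $p=\Oh(D\log D)$.

We end with $\lambda^{\Oh(1)}$ forms over such fields $\mathbb F_p$, and
they do not depend on the point. We tabulate each of them on all of
$\mathbb F_p^{n+1}$, substituting one variable at a time. This costs
$\Oh(D\log D)^n\lambda^{\Oh(1)}$, which is at most
$D^{(1+\delta)n}\lambda^{\Oh(1)}$ because $D\ge n\ge n_0(\delta)$. An
evaluation now consists of $\lambda^{\Oh(1)}$ reductions, table look-ups
and Chinese remainderings.
\end{proof}

\subsection{Few variables}

\begin{definition}
A \emph{chart of size} $\gamma$ is an affine map $\psi(u)=a+Bu$ from
$\C^n$ to $\C^{n+1}$ such that $D$, $\|[a,B]\|$ and $\|[a,B]^{-1}\|$ are
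at most $2^\gamma$, and $1\le\|\psi(u)\|^D\le2^\gamma$ for $\|u\|\le6$.
A family of charts \emph{covers} $\proj^n$ if every point of $\proj^n$
has a representative $\psi(u)$ with $\psi$ in the family and $\|u\|\le1$.
\end{definition}

\begin{proposition}\label{prop:models}
Let $n$ be fixed. There are $\Oh(D^n)$ charts of size $\Oh(\log D)$ which
cover $\proj^n$ and have the following property. Given $f\in\Hd$ with
$\|f\|\le2$ and $\beta\ge\log D$, one can compute for every chart $\psi$
a polynomial map $F_\psi$ of degree $\Oh(\beta)$, with dyadic
coefficients of bit-size $\Oh(\beta)$, such that
$$
  \|f\circ\psi-F_\psi\|\le2^{-20\beta}\quad\mbox{on }B(0,4).
$$
The total bit-cost is $D^n\beta^{\Oh(1)}$.
\end{proposition}

\begin{proof}
\emph{The charts.} Let $M$ be a power of two between $C\sqrt D$ and
$2C\sqrt D$, where $C$ is large in terms of $n$. Choose
$j\in\{0,\ldots,n\}$ and a vector whose $j$th entry is $1$ and whose
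other entries are in $\{0,\frac1M,\ldots,1\}$. Normalize it to a unit
vector $a$. Let the columns of $B_a$ be the orthonormal basis of
$a^\perp$ obtained by Gram-Schmidt from $a$ and the coordinate vectors
other than the $j$th. Let $\Omega_j$ be the group of diagonal matrices
with $j$th entry $1$ and $M$th roots of unity elsewhere. The charts are
$$
  \psi(u):=\omega\big(a+B_au/\sqrt D\big),\qquad\omega\in\Omega_j.
$$
There are $\Oh(M^{2n})=\Oh(D^n)$ of them. From
$\|\psi(u)\|^2=1+\|u\|^2/D$ we get
$1\le\|\psi(u)\|^D\le e^{\|u\|^2/2}$, so their size is $\Oh(\log D)$.
Scale a point of $\proj^n$ so that its largest coordinate is $1$, and
round the moduli and arguments of the others. This shows that it is at
angle $\Oh(1/M)$ from some $\omega a$. So the charts cover $\proj^n$ if
$C$ is large.

\emph{From values to models.} The map $f\circ\psi=\sum\varphi_\kappa
u^\kappa$ is $\Oh(1)$ on the polydisc of radius $16$, so
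$\|\varphi_\kappa\|=\Oh(16^{-|\kappa|})$. Its interpolant at the $K^n$
points whose coordinates are $K$th roots of unity is obtained by reducing
all exponents modulo $K$. It therefore differs from $f\circ\psi$ by
$\Oh(4^{-K})$ on $B(0,4)$, and we can take $K=\Oh(\beta)$. An error $\e$
in the values changes the interpolant by at most $\e K^n4^{nK}$ there. So
it is enough to know these values to $\Oh(\beta)$ bits.

\emph{The values.} Fix $j$, $a$, an interpolation point $u$, and a
component $f_i$, of degree $d$. There are $D^{n/2}\beta^{\Oh(1)}$ such
choices. We may replace $a+B_au/\sqrt D$ by a dyadic approximation $x$
with $\Oh(\beta)$ bits, as the derivative of $f_i$ is $\Oh(D)$ at the
points involved. We need, for all $\omega\in\Omega_j$,
$$
  f_i(\omega x)=\sum_\alpha a_\alpha w_\alpha\,\omega^\alpha,
  \qquad w_\alpha:=\binom d\alpha^{1/2}x^\alpha .
$$
The numbers $|w_\alpha|^2/\|x\|^{2d}$ form the multinomial distribution
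with parameters $p_l=|x_l|^2/\|x\|^2$, and $\|x\|^{d}=\Oh(1)$. By
Hoeffding's inequality, the $\alpha$ with $|\alpha_l-dp_l|>\sqrt{DL}$ for
some $l\ne j$ have total mass at most $2ne^{-2L}$. By Cauchy-Schwarz they
contribute $\Oh(e^{-L})$ to the sum. We take $L=\Oh(\beta)$ and discard
them.

Only $\Oh((D\beta)^{n/2})$ terms remain. Each $a_\alpha w_\alpha$ is
computed with bit-cost $\beta^{\Oh(1)}$ in floating-point arithmetic with
$\Oh(\beta)$-bit mantissas, by repeated squaring and from one table of
the numbers $\sqrt{k!}$, $k\le D$. We add up the terms whose exponents
$(\alpha_l)_{l\ne j}$ agree modulo $M$. One fast Fourier transform of
size $M^n$, with $\Oh(\beta)$ bits, then gives all the $f_i(\omega x)$.
The bit-cost for this choice is $D^{n/2}\beta^{\Oh(1)}$.
\end{proof}

\section{Analysis of the Homotopy}\label{sec:homotopy}

The main result of this section is the following.

\begin{theorem}\label{thm:solve}
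Let $\lambda\ge nD$ and let $F_0\in\PD$ have dyadic coefficients of
bit-size at most $\lambda$. A Las Vegas algorithm returns $F\in\PD$ with
$|F-F_0|\le2^{-\lambda}$, having $D^n$ simple zeros $z_j\in\C^n$,
together with points $x_j$ and the matrices $DF(x_j)$, where
$$
  \|x_j-z_j\|\le2^{-\lambda}\quad\mbox{and}\quad\|F(x_j)\|\le2^{-\lambda}.
$$
Its expected bit-cost is $\lambda^{\Oh(n)}$. If $n\ge n_0(\delta)$, it
can be made $D^{(1+\delta)n}\lambda^{\Oh(1)}$.
\end{theorem}

We use the linear homotopy
$$
  Q_t:=(1-t)G+tF,\qquad G(z):=(z_1^D-1,\ldots,z_n^D-1).
$$
Call $F$ \emph{$R$-regular} if, for every $t\in[0,1]$, the system $Q_t$
has $D^n$ zeros $z\in\C^n$ and all of them satisfy $\|z\|\le R$ and
$\|DQ_t(z)^{-1}\|\le R$. The zeros then form $D^n$ disjoint continuous
paths $\z_j(t)$.

\subsection{Making the segment regular}

\begin{proposition}\label{prop:regular}
Let $F_0$ and $\lambda$ be as in Theorem~\ref{thm:solve}. There is
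$\lambda'=\Oh(\lambda)$ with the following property. Draw the real and
imaginary parts of the coefficients of $H\in\PD$ independently and
uniformly from the multiples of $2^{-\lambda'}$ in $[0,2^{-2\lambda})$.
Then $|H|\le2^{-\lambda}$, and $F:=F_0+H$ is $2^{\lambda'}$-regular with
probability at least $\frac12$.
\end{proposition}

\begin{proof}
The bound on $|H|$ follows from $2N_0\le4^{nD}$. Let $Z\subset\PD$
consist of the systems whose homogenization in degree $D$ lies in
$\Sigma$ or has a zero with $X_0=0$. The second condition is the
vanishing of a resultant of degree $nD^{n-1}$. So $Z$ is a hypersurface
of degree $2^{\Oh(\lambda)}$.

Suppose $\dist(Q,Z)\ge\theta>0$. Then $Q$ has $D^n$ zeros in $\C^n$. Let
$z$ be one of them and $z_j$ its largest coordinate. If $|z_j|\ge1$, the
part $Q^{\rm top}$ of degree $D$ satisfies
$\|Q^{\rm top}(z)\|\le\sqrt{N_0}\,|Q|\,|z_j|^{D-1}$. Subtracting
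$Q^{\rm top}(z)X_j^D/z_j^D$ from $Q$ creates the zero $(0:z)$. Hence
$|z_j|\le\max\{1,\sqrt{N_0}\,|Q|/\theta\}$. Next, there is a matrix $E$
of rank one and norm $\|DQ(z)^{-1}\|^{-1}$ such that $z$ is a multiple
zero of $Q-E(X-z)$. Hence $\|DQ(z)^{-1}\|\le(1+\|z\|)/\theta$. It is
thus enough to show that, with probability at least $\frac12$, the whole
segment stays at a distance $\theta=2^{-\Oh(\lambda)}$ from $Z$.

We claim that $\dist(G,Z)\ge\kappa:=1/(8\sqrt{N_0})$. If
$|Q-G|\le\kappa$, the moduli of the coefficients of each $Q_i-G_i$ add up
to at most $\frac18$. Homogenize, and let $x$ be a zero with
$\max_j|x_j|=1$. Then $|x_i^D-x_0^D|\le\frac18$ for all $i$, so
$|x_j|^D\ge\frac34$ for all $j\ge0$. The matrix
$(x_j\,\partial Q_i/\partial X_j(x))_{i,j\ge1}$ differs from
${\rm diag}(Dx_i^D)$ by a matrix with absolute row sums at most $D/8$.
So it is invertible, and the claim follows.

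Let $V=2^{\Oh(\lambda)}$ bound $|F-G|$. For $t\le t_0:=\kappa/(2V)$ we
have $\dist(Q_t,Z)\ge\kappa/2$. Now let $H$ be, for a moment, uniform in
the full cube. For $t\ge t_0$ the system $Q_t$ is uniform in a cube of
side at least $t_02^{-2\lambda}$. By Lemma~\ref{lem:tube}, it is within
$3\theta$ of $Z$ with probability at most $2^{\Oh(\lambda)}\theta^2$. We
take a union bound over $\Oh(V/\theta)$ values of $t$ spaced at most
$\theta/V$ apart. For a suitable $\theta=2^{-\Oh(\lambda)}$ with
$\theta\le\kappa/4$, the segment then stays at distance $2\theta$ from
$Z$ with probability at least $\frac12$. Rounding $H$ down to the grid
moves it by at most $\theta$ if $\lambda'$ is large enough.
\end{proof}

\subsection{Following one path}

In this subsection and the next, $F$ is as in
Proposition~\ref{prop:regular} and is $2^{\lambda'}$-regular. We fix the
following parameters.
\begin{itemize}
\item $S\ge2^{\lambda'+2}$ is a power of two bounding the first and
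second derivatives of $(t,z)\mapsto Q_t(z)$ for $|t|\le2$,
$\|z\|\le2^{\lambda'}+2$. We put $\eta:=S^{-10}$.
\item $A:=2^{32}nS^3$, and $\Lambda\ge1$ bounds $\|DQ_t(z)\|$ for
$|t|\le2$, $\|z\|\le A+1$.
\item $K$ is the least power of two with $2^K\ge80\,nA\Lambda S/\eta$.
We put $\tau:=(\eta/32K)^K/K$ and $s_k:=k\eta/(8K)$ for $0\le k<K$.
\end{itemize}
With the obvious choices of $S$ and $\Lambda$, the numbers $\log S$, $K$
and $\log(1/\tau)$ are $\lambda^{\Oh(1)}$.

Let $t\in[0,1]$, $\|x-\z_j(t)\|\le\eta$, and $s\in\C$ with
$|s|\le2\eta$. Then $\|DQ_{t+s}(x)^{-1}\|\le S$ and
$\|Q_{t+s}(x)\|\le3S\eta$, so Lemma~\ref{lem:newton} applies with $R=S$.
For $x=\z_j(t)$ it shows that $\z_j$ extends holomorphically to the disc
of radius $2\eta$ about $t$, where it moves by at most $6S^2\eta$. For
general $x$ it shows that $\z_j(t+s)$ can be computed from $x$ to any
accuracy.

Below, $\|c\|_1$ is the sum of the absolute values of the real and
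imaginary parts of $c\in\C^n$. Thus $\|c\|\le\|c\|_1\le2n\|c\|$.

\algo
\> Algorithm {\sf Track}\\[2pt]
\> {\bf input} $x$ with $\|x-\z_j(0)\|\le\eta$\\[2pt]
\>\> $t:=0$\\[2pt]
\>\> {\tt repeat}\\[2pt]
\>\>\> for all $k<K$ compute from $x$ a point $y_k$ with
       $\|y_k-\z_j(t+s_k)\|\le\tau$\\[2pt]
\>\>\> $p:=$ the polynomial curve of degree $<K$ with $p(s_k)=y_k$\\[2pt]
\>\>\> expand $Q_{t+s}(p(s))=\sum_l c_ls^l$\\[2pt]
\>\>\> $h:=$ the largest of $1,\frac12,\ldots,\frac\eta{32}$ with
       $\sum_l\|c_l\|_1h^l\le\frac{\eta}{4S}$\\[2pt]
\>\>\> $h:=\min\{h,1-t\}$,\quad $t:=t+h$\\[2pt]
\>\>\> $x:=p(h)$, rounded with error at most $\eta/2$\\[2pt]
\>\> {\tt until} $t=1$\\[2pt]
\>\> {\tt RETURN} $x$
\falgo

That an admissible $h$ always exists is shown in
Lemma~\ref{lem:long} below.

\begin{lemma}\label{lem:correct}
Every iteration of {\sf Track} preserves $\|x-\z_j(t)\|\le\eta$. It takes
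$\lambda^{\Oh(1)}$ bit operations and $\lambda^{\Oh(1)}$ exact
evaluations of $F$ at points of bit-size $\lambda^{\Oh(1)}$.
\end{lemma}

\begin{proof}
For $s\in[0,h]$ we have $\|Q_{t+s}(p(s))\|\le\eta/(4S)$. By
Lemma~\ref{lem:newton}(i) at the point $\z_j(t+s)$, the continuous
function $\|p(s)-\z_j(t+s)\|$ takes no value in $(\eta/2,1/(2S^2)]$. At
$s=0$ it is at most $\tau\le\eta/2$. Hence it is at most $\eta/2$ at
$s=h$.

The $y_k$ come from Lemma~\ref{lem:newton}(ii). A Jacobian matrix is
obtained exactly by interpolation along $n$ lines, and the $c_l$ by
interpolation from $KD+1$ integer values of $s$. All bit-sizes are
$\lambda^{\Oh(1)}$, since $x$ is rounded and $t$ is always a multiple of
$\eta/32$.
\end{proof}

\subsection{Counting the steps on all paths}

We have no useful bound on the number of steps along a particular path.
Their sum, however, is small.

\begin{proposition}\label{prop:steps}
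The $D^n$ executions of {\sf Track} together perform
$\Oh(n^2D^n\log(1/\eta))$ iterations.
\end{proposition}

For the purpose of the analysis only, replace $G$ and $F$ by generic
systems very close to them. Let $\tilde Q_t$ be the resulting pencil and
$\tilde\z_j$ its paths. By compactness we can take it so close that
\begin{enumerate}
\item[(a)] $\tilde\z_j$ is holomorphic, and within $\tau$ of $\z_j$, on
every closed disc of radius $\eta$ centered in $[0,1]$;
\item[(b)] $\|Q_t(z)-\tilde Q_t(z)\|\le2^{-K}$ for $|t|\le2$ and
$\|z\|\le A$.
\end{enumerate}
After homogenization, $\tilde Q$ defines $n$ generic divisors of bidegree
$(1,D)$ in $\proj^1\times\proj^n$. By Bertini's theorem they meet in a
smooth connected curve $\Gamma$. The projection $t:\Gamma\to\proj^1$ has
degree $D^n$, and a hyperplane of $\proj^n$ has degree $nD^{n-1}$ on
$\Gamma$. By adjunction, the canonical class of $\Gamma$ is cut out by
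the bidegree $(n-2,\,nD-n-1)$. Let $e_P$ be the ramification index of $t$
at $P\in\Gamma$. The Riemann-Hurwitz formula gives
$$
 \sum_{P}(e_P-1)=nD^n+(nD-n-1)\,nD^{n-1}=n(n+1)(D-1)D^{n-1}.
$$
Call $P$ \emph{special} if $e_P>1$, or if $P$ lies on one of the $2n+1$
hyperplanes $X_0=0$, $X_i=0$, $X_i=2X_0$. None of these contains
$\Gamma$, as the fiber over $t=0$ shows. Therefore
\begin{equation}\label{eq:special}
 \sum_{P\ \rm special}e_P\;\le\;2n(n+1)D^n+(2n+1)nD^{n-1}\;\le\;6n^2D^n.
\end{equation}

For $t\in[0,1]$ let $\sigma_j(t)$ be the largest $\sigma\in[0,1]$ such
that $\tilde\z_j$ extends to the open disc of radius $\sigma$ about $t$
as a holomorphic map to $\C^n$, none of whose coordinates takes the value
$0$ or $2$. The function $\sigma_j$ is $1$-Lipschitz. Put
$$
   \rho_j(t):=\max\{\eta,\ \sigma_j(t)/2\}.
$$
The two omitted values serve to control the growth of $\tilde\z_j$, for
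which the degree of $\Gamma$ would give a far too weak bound.

\begin{lemma}\label{lem:long}
At the parameter $t$ on the $j$th path, every $h\le\rho_j(t)/16$ passes
the test in {\sf Track}. Hence every step but the last has length at
least $\rho_j(t)/32$.
\end{lemma}

\begin{proof}
Write $\rho=\rho_j(t)$. We first show $\|\tilde\z_j(t+s)\|\le A$ for
$|s|\le\rho$. If $\rho=\eta$ this follows from (a). Otherwise we use
Schottky's theorem in the form given by Ahlfors~\cite{Ahlfors}: a
holomorphic function $\varphi$ on the unit disc that omits $0$ and $1$
satisfies
$$
 \ln|\varphi(w)|\le\frac{1+|w|}{1-|w|}\big(7+\max\{0,\ln|\varphi(0)|\}\big).
$$
Applied to half of each coordinate, with $|w|\le\frac12$, it bounds that
coordinate by $2e^{21}S^3\le A/n$.

Now let $|s|\le\rho/8$. The nodes $s_k$ lie in $[0,\rho/8]$. By Hermite's
contour formula on the circle of radius $\rho$, the function
$\tilde\z_j(t+s)$ differs from its interpolant at these nodes by at most
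$\frac87A(\frac27)^K\le2A\,2^{-K}$. The $y_k$ differ from the
interpolated values by at most $2\tau$, and the Lagrange basis
polynomials are bounded by $(16K/\eta)^K$. So
$$
 \|p(s)-\tilde\z_j(t+s)\|\le2A\,2^{-K}+2\tau K(16K/\eta)^K
 \le4A\,2^{-K}\le1 .
$$
Together with (b), this gives $\|Q_{t+s}(p(s))\|\le5A\Lambda2^{-K}$ for
$|s|\le\rho/8$. By Cauchy's estimates,
$\sum_l\|c_l\|_1(\rho/16)^l\le20\,nA\Lambda2^{-K}\le\eta/(4S)$.
\end{proof}

\begin{lemma}\label{lem:charge}
For every $t_0\in[0,1]$,
$$
 \sum_{j=1}^{D^n}\frac1{\rho_j(t_0)}\le2D^n+
 \sum_{P}\frac{e_P}{\max\{\eta,\ |t_0-t(P)|/2\}},
$$
where $P$ runs over the special points with $t(P)\ne\infty$.
\end{lemma}

\begin{proof}
An index with $\sigma_j(t_0)=1$ contributes $2$. To every other index $j$
we attach a special point $P$ with $|t(P)-t_0|=\sigma_j(t_0)$.

If $\sigma_j(t_0)=0$ we take the point $(t_0,\tilde\z_j(t_0))$ itself.
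Otherwise $\tilde\z_j$ defines a holomorphic section of
$t:\Gamma\to\proj^1$ over the open disc of radius $\sigma_j(t_0)$. This
section meets no special point, since a holomorphic section cannot pass
through a ramification point. As $t$ is a finite branched covering, the
section extends continuously to the closed disc. If none of its boundary
values were special, it would extend to a larger disc and still avoid the
special points. We let $P$ be a special boundary value.

In this second case the section lifts the segment from $t(P)$ to $t_0$ to
a path that starts at $P$, meets no further ramification point, and ends
at $(t_0,\tilde\z_j(t_0))$. Such a lift is determined by its germ at $P$,
and there are only $e_P$ germs. So each $P$ is attached to at most $e_P$
indices.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:steps}]
On $[t,t+\rho_j(t)/32]$ the function $\rho_j$ is at most $2\rho_j(t)$. By
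Lemma~\ref{lem:long}, the $j$th path therefore takes at most
$1+64\int_0^1dt/\rho_j(t)$ iterations. For every $w\in\C$,
$$
 \int_0^1\frac{dt}{\max\{\eta,|t-w|/2\}}\le
 \int_{-1}^1\frac{du}{\max\{\eta,|u|/2\}}\le4\big(1+\ln(1/\eta)\big).
$$
Now integrate Lemma~\ref{lem:charge} and use~\eqref{eq:special}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:solve}}

Draw $F$ as in Proposition~\ref{prop:regular} and run {\sf Track} from
all the zeros of $G$. Put $R:=nS$ and $\e:=2^{-\lambda}/(32D^nR^4)$.
Refine each output $x_j$ by Lemma~\ref{lem:newton}(ii) until
$\|F(x_j)\|\le\e$. If $F$ is $2^{\lambda'}$-regular, then by
Lemma~\ref{lem:correct} and Proposition~\ref{prop:steps} all this takes
$D^n\lambda^{\Oh(1)}$ bit operations and evaluations, on numbers of
bit-size $\lambda^{\Oh(1)}$. We abandon the attempt if these bounds are
exceeded or an instruction cannot be carried out.

Otherwise we check that $\|x_j\|\le2^{\lambda'}+1$ and that the Frobenius
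norm of $DF(x_j)^{-1}$ is at most $R$, for all $j$. We also check that
Lemma~\ref{lem:sort}, with gap $4R\e$, splits the $x_j$ into singletons.
If the checks succeed, Lemma~\ref{lem:newton} gives a simple zero $z_j$
within $2R\e\le2^{-\lambda}$ of each $x_j$, and the $z_j$ are distinct.
So the output is correct, whether or not $F$ is regular. If they fail we
draw a new $F$.

When $F$ is $2^{\lambda'}$-regular the checks do succeed. Indeed, its
zeros are then more than $1/(2S^2)$ apart, and this exceeds
$(D^n\sqrt{2n}+1)\,4R\e$. So the expected number of attempts is at most
two. Evaluating term by term gives the first cost bound, and applying
Proposition~\ref{prop:KU} to $F$ gives the second.\qed

\section{Proof of Theorem~A}\label{sec:A}

We first pass from the perturbed polynomial system back to the map it
approximates.

\begin{proposition}\label{prop:local}
Let $2^\beta\ge16n$. Let $\Phi$ be holomorphic near $B(0,4)$, with
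$\|D^2\Phi\|\le2^\beta$ on this ball. Suppose we are given a polynomial
map $F_0$ of degree at most $d$, $d\ge2$, with dyadic coefficients of
bit-size at most $\ell$, such that $\|\Phi-F_0\|\le2^{-20\beta}$ on
$B(0,4)$. Then one application of Theorem~\ref{thm:solve}, in degree $d$
and with $\lambda=20\beta+3nd+\ell$, yields a list of at most $d^n$
points such that
\begin{enumerate}
\item[(i)] each listed point is within $2^{-10\beta}$ of a zero $z$ of
$\Phi$ with $\|z\|\le2$ and $\|D\Phi(z)^{-1}\|\le2^{2\beta}$;
\item[(ii)] each zero $z$ of $\Phi$ with $\|z\|\le1$ and
$\|D\Phi(z)^{-1}\|\le2^\beta$ is within $2^{-10\beta}$ of a listed point.
\end{enumerate}
\end{proposition}

\begin{proof}
The system $F$ that is returned satisfies $\|\Phi-F\|\le2^{1-20\beta}$ on
$B(0,4)$. By Cauchy's estimates, the same bound holds on $B(0,2)$ for the
first two derivatives of $\Phi-F$. We list those $x_j$ for which
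$\|x_j\|\le\frac32$ and the Frobenius norm of $DF(x_j)^{-1}$ is at most
$n2^{\beta+2}$.

A listed point has $\|\Phi(x_j)\|\le3\cdot2^{-20\beta}$ and
$\|D\Phi(x_j)^{-1}\|\le n2^{\beta+3}\le2^{2\beta-1}$. So (i) follows from
Lemma~\ref{lem:newton} with $R=2^{2\beta}$.

For (ii), apply Lemma~\ref{lem:newton} to $F$ at $z$ with
$R=2^{\beta+1}$. It gives a simple zero of $F$ within $2^{3-19\beta}$ of
$z$. By B\'ezout's inequality this zero is one of the $z_j$. Then
$\|x_j-z\|\le2^{-10\beta}$ and $\|DF(x_j)^{-1}\|\le2^{\beta+2}$, so $x_j$
is listed.
\end{proof}

Next we compare the affine and the projective condition.

\begin{lemma}\label{lem:chart}
Let $\frac12\le\|f\|\le2$, let $\psi$ be a chart of size $\gamma$, and
put $\Phi:=f\circ\psi$. On $B(0,4)$ we have $\|D^2\Phi\|\le2^{\gamma+1}$
and $\dpr(\psi(u),\psi(u'))\le2^{\gamma+1}\|u-u'\|$. If $\Phi(u)=0$ and
$\|u\|\le2$ then
$$
 2^{-\gamma-3}\|D\Phi(u)^{-1}\|\le\mun(f,\psi(u))
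 \le2^{3\gamma+1}\|D\Phi(u)^{-1}\|.
$$
\end{lemma}

\begin{proof}
The first claim follows by Cauchy's estimates from
$\|\Phi\|\le2^{\gamma+1}$ on $B(0,6)$, and the second from
$\|\psi\|\ge1$. Let $x=\psi(u)$ be a zero and $\pi$ the orthogonal
projection onto $T_x$. As $Df(x)x=0$, we have
$D\Phi(u)=Df(x)_{|T_x}\,\pi B$. Clearly $\|\pi B\|\le2^\gamma$. For
$v\in\C^n$ there is $s\in\C$ with
$\pi Bv=Bv-sx=[a,B](-s,\,v-su)$, whence
$\|v\|\le3\cdot2^\gamma\|\pi Bv\|$. Finally, the diagonal entries in the
definition of $\mun$ lie in $[1,2^{2\gamma}]$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Suppose we have charts of size $\gamma$ covering $\proj^n$, an integer
$\beta\ge b+3\gamma+4$, and for each chart a dyadic polynomial map within
$2^{-20\beta}$ of $f\circ\psi$ on $B(0,4)$. Apply
Proposition~\ref{prop:local} in each chart. For each listed point $u$,
record $\psi(u)$ with error at most $2^{-10\beta}$. Let $k\ge1$ bound the
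total number of recorded points, and suppose $2^\beta\ge16nk$.

By Lemma~\ref{lem:chart}, every recorded point is within $2^{-9\beta}$ of
a zero of $f$ with $\mun\le2^{3\beta}$. Also, every zero with
$\mun\le2^b$ is within $2^{-9\beta}$ of a recorded point. Since
$3D^{3/2}\le2^\beta$, Theorem~\ref{thm:known}(i) shows that the recorded
points are approximate zeros, and that distinct zeros with
$\mun\le2^{3\beta}$ are more than $2^{-4\beta}$ apart.

To remove duplicates, map $x$ to $xx^*/\|x\|^2$. This turns $\dpr$ into
the Euclidean distance $\sqrt2\sin\dpr$. Apply Lemma~\ref{lem:sort} with
gap $2^{-8\beta}$. Points associated with the same zero fall in the same
group, and the groups have diameter at most $2^{-7\beta}$. So the groups
correspond exactly to the zeros, and we return one point from each. It
remains to choose the charts.

\emph{Fixed $n$.} Use Proposition~\ref{prop:models}. Here
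$\gamma=\Oh(\log D)$ and $k=\Oh(D^n\beta^n)$, so a large constant
multiple of $b+\log D$ will do for $\beta$. Each of the $\Oh(D^n)$ local
problems has $\lambda=\Oh(\beta)$ and expected bit-cost $\beta^{\Oh(1)}$.
The total is $D^n(b+\log D)^{\Oh(1)}$. This proves the last assertion of
the theorem, and also the first for any finite set of values of $n$.

\emph{Large $n$.} Use the $n+1$ charts in which one coordinate is $1$ and
the others are $nu_1,\ldots,nu_n$. They cover $\proj^n$ and have size
$\Oh(nD)$. Now $k\le(n+1)D^n$, so a large constant multiple of $b+nD$
will do for $\beta$. As $f\circ\psi\in\PD$, we obtain $F_0$ by rounding
its coefficients to $\Oh(\beta)$ bits. For $n\ge n_0(\delta/2)$, the
expected bit-cost is $D^{(1+\delta/2)n}(b+nD)^C$ with $C$ universal.
Finally, $(2nD)^C\le D^{\delta n/2}$ for all $D\ge2$ once $n$ is large in
terms of $\delta$.
\end{proof}

We note for later use that each returned point $x$ comes with its chart
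and its local coordinates. So for any further form $g$ of degree $D$ with
$\|g\|\le1$, all the numbers $|g(x)|/\|x\|^D$ can be computed with error
$2^{-b}$ within the same cost bound. For small $n$ one uses the local
models of $g$, and for large $n$ Proposition~\ref{prop:KU}.

\section{Proof of Theorem~B}\label{sec:B}

{\bf (i)} Run the algorithm of Theorem~A, for $\delta/2$, with
$b=1,2,4,\ldots$ until it returns $\Dn$ points. This happens at the
latest when $2^b\ge\mum(f)$, which gives the first bound. By
Theorem~\ref{thm:known}(iii), the probability that $\log\mum(f)\ge s$ is
at most $nN\Dn\,4^{-s}$. Hence, for fixed $c$, the average of
$(1+\log\mum(f))^c$ is at most a constant times $(n\log D)^c$. This is in
turn at most a constant times $D^{\delta n/2}$.

{\bf (ii)} Read a system $f_0$ with $\|f_0-f\|\le2^{-b-1}$. Put
$\tilde f:=f_0+h$, with $h$ drawn as in Corollary~\ref{cor:perturb} for
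$b+1$. By Theorem~\ref{thm:known}(ii), with probability at least
$\frac34$ we have $\mum(\tilde f)\le2^{b'}$, where $b'=b+\Oh(n\log D)$.
Run the algorithm of Theorem~A, for $\delta/2$, on $(\tilde f,b')$. If it
returns fewer than $\Dn$ points, draw a new $h$.\qed

\section{Proof of Theorem~C}\label{sec:C}

We solve $n$ random combinations of the equations and keep the best zero.
Put $W:=D^n(204\,m^3)^{2n}$ and $\ell:=\lceil\log(10W)\rceil$. Let
$E=[I_n,E']$ be the $n\times m$ matrix in which the real and imaginary
parts of the entries of $E'$ are independent and uniform among the
multiples of $2^{-\ell}$ in $[0,1)$. Then $\|E'\|\le m$ and
$\|E\|\le2m$.

\begin{lemma}\label{lem:slice}
Let $\e>0$, and let $Y\subset\C^m$ be an irreducible variety of dimension
$n$ and degree at most $D^n$ containing a point $y_0$ with
$\|y_0\|\le\e$. With probability at least $\frac34$ there is $y\in Y$
with $Ey=0$ and $\|y\|\le40W\e$.
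\end{lemma}

\begin{proof}
Put $r:=40W\e$ and $s:=4m\e$. Take a maximal $\e$-separated subset of
$Y\cap B(0,r)$. By~\eqref{eq:lelong} it has at most $D^n(3r/\e)^{2n}$
points. Call one of them, $y$, \emph{bad} if $\|y\|\ge r/2$ and
$\|Ey\|\le s$.

Fix $y=(y',y'')\in\C^n\times\C^{m-n}$ with $\|y\|\ge r/2$. If
$\|y''\|\le r/(8m)$ then $\|Ey\|>r/4\ge s$. Otherwise some coordinate of
$y''$ has modulus at least $r/(8m^2)$. Condition on the other columns of
$E'$. For $y$ to be bad, each of the $n$ entries in the remaining column
must lie in a prescribed disc of radius $8m^2s/r$. As $2^{-\ell}\le s/r$,
this has probability at most $(17m^2s/r)^{2n}$. So the expected number of
bad points is at most $W$.

With probability at least $\frac34$ there are at most $4W$ bad points.
Since $8W\e<r/4$, some $\rho\in[3r/4,r]$ then differs by more than $\e$
from the norm of each of them. Any $y\in Y$ with $\|y\|=\rho$ is within
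$\e$ of a point of our subset, which has norm at least $r/2$ and is not
bad. Hence $\|Ey\|>s-2m\e\ge\|Ey_0\|$.

By compactness, there is an open ball $U\subset\C^n$ about $0$ that
contains $Ey_0$ but no $Ey$ with $y\in Y$ and $\|y\|=\rho$. So $E$ maps
the nonempty set $\{y\in Y:\|y\|<\rho,\ Ey\in U\}$ properly to $U$. The
fibers are compact analytic subsets of $\C^m$, hence finite. By Remmert's
theorem the image is an analytic subset of $U$ of dimension $n$. It is
therefore all of $U$, and contains $0$.
\end{proof}

\begin{proof}[Proof of Theorem~C]
Let $\e_0$ be the largest power of two below $2^{-b}/(100W)$. Draw $E$
and, independently, a system $h$ of $n$ forms with $\|h\|\le\e_0$ as in
Corollary~\ref{cor:perturb}. Put $\tilde f:=f+(h,0)$ and
$q:=E\tilde f=Ef+h$. With probability at least $\frac34$,
\begin{equation}\label{eq:good}
   \dist(q,\Sigma)\ge\e_0D^{-\Oh(n)}.
\end{equation}
This also bounds $\|q\|$ from below, so we give up if $\|q\|$ is too
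small. Otherwise we rescale $q$ and apply Theorem~A with
$b'=b+\Oh(n\log(mD))$. If~\eqref{eq:good} holds we obtain all the zeros
of $q$, by Theorem~\ref{thm:known}(ii). We evaluate $\|f(x)\|/\|x\|^D$ at
the returned points, as noted at the end of Section~\ref{sec:A}, and
output the best one. This function is $\Oh(D)$-Lipschitz on $\proj^n$.
So, for a suitable $b'$, the value at the output exceeds the minimum over
the zeros of $q$ by at most $2^{-b-1}$. The cost is as stated if
Theorem~A is used for $\delta/2$.

It remains to bound that minimum. Let $x_*$ be a unit vector with
$\|f(x_*)\|=\nu(f)$, and put $g(x):=\langle x,x_*\rangle^D$. Let $Y$ be
the closure of the image of $\tilde f/g$, which is a polynomial map of
degree at most $D$ on the affine space $\{g\ne0\}\subset\proj^n$. This
irreducible variety does not depend on $E$. It contains
$y_0:=\tilde f(x_*)$, of norm at most $\e:=\nu(f)+\e_0$.

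If $\dim Y=n$ then $\deg Y\le D^n$ by B\'ezout's inequality, and
Lemma~\ref{lem:slice} applies. And~\eqref{eq:good} does force
$\dim Y=n$: at most $D^{n-1}$ of the $D^n$ simple zeros of $q$ lie in a
hyperplane, and at a simple zero where $g\ne0$ the map $q/g$ has
rank~$n$. So, with probability at least $\frac12$, \eqref{eq:good} holds
and there is $y\in Y$ with $Ey=0$ and $\|y\|\le40W\e$.

Write $y=\lim\tilde f(x_k)/g(x_k)$ with unit vectors $x_k$, and let $x$
be a limit point of the $x_k$. Then $\tilde f(x)=g(x)y$ and
$|g(x)|\le1$. Hence $q(x)=0$ and
$$
  \|f(x)\|\le\|y\|+\e_0\le41W\nu(f)+2^{-b-1}.
$$
As $41W=(mD)^{\Oh(n)}$, the theorem follows.
\end{proof}

{\small
\begin{thebibliography}{99}

\bibitem{Ahlfors}
L.~V. Ahlfors.
\newblock An extension of Schwarz's lemma.
\newblock {\em Trans. Amer. Math. Soc.}, 43:359--364, 1938.

\bibitem{BP}
C.~Beltr\'an and L.~M. Pardo.
\newblock Fast linear homotopy to find approximate zeros of polynomial systems.
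\newblock {\em Found. Comput. Math.}, 11:95--129, 2011.

\bibitem{BCPR}
I.~Briquel, F.~Cucker, J.~Pe\~na, and V.~Roshchina.
\newblock Fast computation of zeros of polynomial systems with bounded
degree under finite-precision.
\newblock {\em Math. Comp.}, 83:1279--1317, 2014.

\bibitem{BC}
P.~B\"urgisser and F.~Cucker.
\newblock On a problem posed by Steve Smale.
\newblock {\em Ann. of Math.}, 174:1785--1836, 2011.

\bibitem{BJ}
L.~Bus\'e and J.-P. Jouanolou.
\newblock On the discriminant scheme of homogeneous polynomials.
\newblock {\em Math. Comput. Sci.}, 8:175--234, 2014.

\bibitem{Chirka}
E.~M. Chirka.
\newblock {\em Complex Analytic Sets}.
\newblock Kluwer, 1989.

\bibitem{CC}
D.~V. Chudnovsky and G.~V. Chudnovsky.
\newblock On expansion of algebraic functions in power and Puiseux series, I.
\newblock {\em J. Complexity}, 2:271--294, 1986.

\bibitem{CS}
F.~Cucker and S.~Smale.
\newblock Complexity estimates depending on condition and round-off error.
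\newblock {\em J. ACM}, 46:113--184, 1999.

\bibitem{Demmel}
J.~Demmel.
\newblock The probability that a numerical analysis problem is difficult.
\newblock {\em Math. Comp.}, 50:449--480, 1988.

\bibitem{GHHKS}
S.~Ghosh, P.~Harsha, S.~Herdade, M.~Kumar, and R.~Saptharishi.
\newblock Fast numerical multivariate multipoint evaluation.
\newblock In {\em Proc. 64th IEEE Symp. on Foundations of Computer Science}, 2023.

\bibitem{GLS}
M.~Giusti, G.~Lecerf, and B.~Salvy.
\newblock A Gr\"obner free alternative for polynomial system solving.
\newblock {\em J. Complexity}, 17:154--211, 2001.

\bibitem{HL}
J.~van~der Hoeven and G.~Lecerf.
\newblock On the complexity exponent of polynomial system solving.
\newblock {\em Found. Comput. Math.}, 21:1--57, 2021.

\bibitem{IM}
R.~Imbach and G.~Moroz.
\newblock Fast evaluation and root finding for polynomials with
floating-point coefficients.
\newblock In {\em Proc. ISSAC}, 2023.

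\bibitem{KU}
K.~S. Kedlaya and C.~Umans.
\newblock Fast polynomial factorization and modular composition.
\newblock {\em SIAM J. Comput.}, 40:1767--1802, 2011.

\bibitem{KMS}
M.-H. Kim, M.~Martens, and S.~Sutherland.
\newblock Geometry of polynomials and root-finding via path-lifting.
\newblock {\em Nonlinearity}, 31:414--457, 2018.

\bibitem{La17}
P.~Lairez.
\newblock A deterministic algorithm to compute approximate roots of
polynomial systems in polynomial average time.
\newblock {\em Found. Comput. Math.}, 17:1265--1292, 2017.

\bibitem{La20}
P.~Lairez.
\newblock Rigid continuation paths I. Quasilinear average complexity for
solving polynomial systems.
\newblock {\em J. Amer. Math. Soc.}, 33:487--526, 2020.

\bibitem{Moroz}
G.~Moroz.
\newblock New data structure for univariate polynomial approximation and
applications to root isolation, numerical multipoint evaluation, and
other problems.
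\newblock In {\em Proc. 62nd IEEE Symp. on Foundations of Computer Science}, 2021.

\bibitem{Re87}
J.~Renegar.
\newblock On the efficiency of Newton's method in approximating all zeros
of a system of complex polynomials.
\newblock {\em Math. Oper. Res.}, 12:121--148, 1987.

\bibitem{Re89}
J.~Renegar.
\newblock On the worst-case arithmetic complexity of approximating zeros
of systems of polynomials.
\newblock {\em SIAM J. Comput.}, 18:350--370, 1989.

\bibitem{Bez1}
M.~Shub and S.~Smale.
\newblock Complexity of B\'ezout's theorem I: Geometric aspects.
\newblock {\em J. Amer. Math. Soc.}, 6:459--501, 1993.

\bibitem{Smale}
S.~Smale.
\newblock Mathematical problems for the next century.
\newblock In {\em Mathematics: Frontiers and Perspectives}, pages 271--294.
Amer. Math. Soc., 2000.

\bibitem{TVV}
S.~Telen, M.~Van~Barel, and J.~Verschelde.
\newblock A robust numerical path tracking algorithm for polynomial
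homotopy continuation.
\newblock {\em SIAM J. Sci. Comput.}, 42:A3610--A3637, 2020.

\end{thebibliography}
}

\end{document}
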